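\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\qQ}{\mathbb{Q}}
\newcommand{\zZ}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
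\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{fact}[subsection]{Fact}
\newtheorem{construction}[subsection]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{examples}[subsection]{Examples}

\title[Infinitesimal K-theory of smooth and proper categories]{Infinitesimal K-theory of smooth and proper categories and of curved algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorem of Dundas, Goodwillie and McCarthy computes the change of algebraic K-theory along a nilpotent extension of connective rings. It is false for general differential graded algebras.

We prove that it holds for every smooth and proper category over a connective commutative ring spectrum, and more generally for every bounded below algebra of finite type. The same is true with any truncating invariant in place of the fiber of the cyclotomic trace. Neither hypothesis on the algebra can be dropped.

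We deduce the noncommutative form of the infinitesimal Hodge conjecture for one-parameter curved deformations of a smooth and proper algebra over a number field. A module is, to every finite order, an iterated cone of unobstructed modules if and only if its Chern character stays in the Hodge filtration.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Motivation}

This article asks which modules a curved algebra has, and answers the question at the level of K-theory.

Positselski \cite{Pos} and Bellier-Mill\`es and Drummond-Cole \cite{BD} make curved algebras accessible to homotopy theory by treating them as complete deformations of differential graded (dg) algebras. The basic example is an algebra $A$ over $k[[t]]$ whose curvature $\theta$ is divisible by $t$. Such an algebra is in general not a module over itself. To produce a module one looks for a matrix $\delta$ over $A$ such that
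\[ \theta+d\delta+\delta^2=0. \]
In Floer theory such a matrix is called a bounding cochain \cite{FOOO}. One would like to know which modules over the dg algebra $A/t$ survive the deformation.

Hodge theory gives a necessary condition. The Chern character of the module, continued horizontally for the Gauss--Manin connection, has to stay in the Hodge filtration; this is the principle behind semiregularity \cite{BF, Pri}. The condition is not sufficient for an individual module, but one may hope that it is sufficient for its class in K-theory.

For formal families of smooth projective varieties over a number field, this hope is a theorem. It is due to Bloch, Esnault and Kerz \cite{BEK} and to Morrow \cite{Mor}, following Green and Griffiths \cite{GG}. The proofs work on affine open subsets, where relative K-theory can be computed by differential forms or by cyclic homology \cite{Goo86}. An abstract smooth and proper category has no affine cover. It is generated by a dg algebra with homology in degrees of both signs, and Goodwillie's theorem fails for some algebras of this kind.

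\subsection*{Our results}

We show that the failure never occurs for smooth and proper algebras. Let $A$ be a smooth and proper algebra over a connective commutative ring spectrum $\Lambda$, and let $R\to S$ be a nilpotent extension of connective $\Lambda$-algebras. Theorem \ref{thm: DGM} says that the square
\[
\begin{tikzcd}
K(A\otimes R) \rar\dar & \TC(A\otimes R)\dar\\
K(A\otimes S) \rar & \TC(A\otimes S)
\end{tikzcd}
\]
is cartesian. The case $A=\Lambda$ is the theorem of Dundas, Goodwillie and McCarthy \cite{DGM}. The case $R=\Lambda$ computes the relative K-theory of an infinitesimal deformation of a smooth and proper category, in any characteristic. Both are instances of Theorem \ref{thm: main}, which concerns all truncating invariants and all bounded below algebras of finite type.

For curved algebras, we obtain that the Hodge-theoretic obstruction is the only one, provided that we are allowed to take cones (Theorem \ref{thm: Hodge}). Another consequence involves no deformation at all: over a number field, every Hochschild class of negative degree of a smooth and proper category is the trace of an endomorphism of an object (Corollary \ref{cor: traces}).

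These results have limits. Theorem \ref{thm: Hodge} produces lifts to every finite order. It does not produce a lift over $k[[t]]$, which is the subject of the variational Hodge conjecture. Moreover, the $\zZ$-grading is essential (Examples \ref{ex: sharp}).

\subsection*{Approach and antecedents}

The proof has three steps.
\begin{enumerate}
\item We attach to any algebra $A$ a sequence of categories $\Qq_w(A)$, its \emph{windows}, whose colimit is $\Perf(A)$. A truncating invariant of a window only notices finitely many homotopy groups of $A$.
\item If $A$ is of finite type, then $\Perf(A)$ is a retract of one window, compatibly with all connective coefficients. This gives the theorem for highly connective extensions $R\to S$.
\item A descending induction removes the connectivity assumption.
\end{enumerate}

We use the language of truncating invariants and the pullback theorem of Land and Tamme \cite{LT}, and the third step is modeled on their proof of nil-invariance. A window is a finite piece of Auslander's formula, which presents a category as a quotient of its functor category by the effaceable functors. For versions of this formula in higher category theory, see Klemenc \cite{Kle} and Saunier and Winges \cite{SW}.

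The Dundas--Goodwillie--McCarthy theorem has been extended beyond connective rings before. Elmanto and Sosnilo \cite{ES} treat categories with a bounded weight structure, and Levy \cite{Lev} treats certain $(-1)$-connective rings. The closest work is that of Levy and Sosnilo \cite{LS}. They treat categories with a \emph{c-structure}, which they resolve by connective rings, and they cover many stacks in this way. Weight structures and c-structures are additional data. We do not use such data, and we are not aware of an earlier result covering all smooth and proper categories. The new ingredient here is the retraction in the second step.

In the curved application, we use the two-sided cone of Lowen and Van den Bergh \cite{LV} (see also \cite{BKP}) to obtain a first supply of modules. The passage from cyclic homology to the Hodge filtration follows the outline of Morrow's argument, with Kaledin's degeneration theorem \cite{Kal, Mat} replacing classical Hodge theory.

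\subsection*{Outline of the remaining contents}

Section \ref{sec: framework} sets up the notions that we need and carries out the third step. Windows are constructed in Section \ref{sec: windows}, and the main theorem is proved in Section \ref{sec: main}. Section \ref{sec: curved} is devoted to curved algebras. A computation with Hochschild homology over the formal disc is postponed to Appendix \ref{app}.

\subsection*{Conventions}

Gradings are homological, so that differentials have degree $-1$ and curvatures have degree $-2$. A spectrum is \emph{$n$-connective} if its homotopy groups vanish in degrees less than $n$. It is \emph{bounded below} if this holds for some $n$.

We fix a connective $E_\infty$-ring $\Lambda$, for instance an ordinary commutative ring. An \emph{algebra} is an $E_1$-algebra over $\Lambda$; when $\Lambda$ is an ordinary ring, this is a dg algebra. Tensor products are derived, and are taken over $\Lambda$ unless we say otherwise.

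We write $\Cat_\Lambda$ for the $\infty$-category of small, idempotent complete, stable $\Lambda$-linear $\infty$-categories, and $\hom$ for their mapping $\Lambda$-modules. Quotients are always idempotent completed. An \emph{exact sequence} consists of a thick subcategory, the ambient category and the quotient. The tensor product of $\Cat_\Lambda$ preserves colimits and exact sequences in each variable, and $\Perf(A)\otimes\Perf(R)\simeq\Perf(A\otimes R)$. We refer to \cite{BGT} for background. K-theory is nonconnective, and $\TC$ is integral topological cyclic homology.

\tableofcontents

\section{The linear framework}\label{sec: framework}

This section introduces the invariants and the algebras with which we work. It ends with a criterion for an invariant to be truncating.

\begin{defi}
A \emph{localizing invariant} is a functor $\Phi$ from $\Cat_\Lambda$ to spectra which sends exact sequences to fiber sequences. We do not require it to preserve filtered colimits. We write $\Phi(R)$ for $\Phi(\Perf R)$.
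\begin{itemize}
\item For $m\geq 0$, we call $\Phi$ \emph{$m$-truncating} if $\Phi(R)\to\Phi(\tau_{\leq m}R)$ is an equivalence for every connective algebra $R$. A $0$-truncating invariant is called \emph{truncating}.
\item A \emph{nilpotent extension} is a map of connective algebras which is surjective on $\pi_0$ with nilpotent kernel.
\end{itemize}
\end{defi}

\begin{fact}\label{fact: truncating}
The fiber $K^{\inf}$ of the cyclotomic trace $K\to\TC$ is a truncating invariant \cite[Theorem 7.0.0.2]{DGM}. If $\Lambda$ is a $\qQ$-algebra, then periodic cyclic homology $\HP(-/\qQ)$ is also truncating \cite{Goo85}. See \cite[Section 3]{LT} for these formulations. On $\qQ$-linear categories, $\TC$ coincides with negative cyclic homology $\HC^-(-/\qQ)$, because the Tate constructions for finite groups in the formula of \cite{NS} vanish.
\end{fact}

\begin{defi}
An algebra $A$ is \emph{proper} if it is perfect as a $\Lambda$-module, and \emph{smooth} if it is perfect as an $A^{\mathrm{op}}\otimes A$-module. It is \emph{of finite type} if $\Perf(A)$ is a compact object of $\Cat_\Lambda$.
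\end{defi}

Retracts of finite cell algebras are of finite type; see To\"en and Vaqui\'e \cite{TV}. The next lemma is also well known.

\begin{lemma}\label{lem: finite type}
A smooth and proper algebra is bounded below and of finite type.
\end{lemma}

\begin{proof}
A perfect module over a connective ring is bounded below. Since $A$ is smooth and proper, the diagonal bimodule defines a coevaluation and an evaluation in $\Cat_\Lambda$, which exhibit $\Perf(A^{\mathrm{op}})$ as the dual of $\Perf(A)$. The space of functors $\Perf(A)\to\Dd$ is therefore the space of objects of $\Perf(A^{\mathrm{op}})\otimes\Dd$. This commutes with filtered colimits in $\Dd$.
\end{proof}

We need the following theorem of Land and Tamme \cite[Main Theorem, Proposition 1.13 and Remark 1.18]{LT}.

\begin{fact}\label{fact: LT}
Let $R\simeq S_1\times_{S_{12}}S_2$ be a pullback of algebras. There is a commutative square of algebras
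\[
\begin{tikzcd}
R\rar\dar & S_2\dar\\
S_1\rar & T
\end{tikzcd}
\]
which every localizing invariant sends to a cartesian square. The underlying spectrum of $T$ is $S_1\otimes_RS_2$, and the maps from $S_1$ and $S_2$ are the canonical ones.
\end{fact}

\begin{prop}\label{prop: descent on m}
Let $\Phi$ be a localizing invariant which is $m$-truncating for some $m\geq0$. Then $\Phi$ is truncating and sends nilpotent extensions to equivalences.
\end{prop}

\begin{proof}
We first prove the following claim. Let $R\to S$ be a square-zero extension of connective algebras whose fiber $I$ is $m$-connective. Then $\Phi(R)\to\Phi(S)$ is an equivalence.

By the definition of a square-zero extension, $R$ is a pullback $S\times_{S\oplus\Sigma I}S$ in which both projections are the given map. Let $T\simeq S\otimes_RS$ be the algebra provided by Fact \ref{fact: LT}. The map $S\simeq R\otimes_RS\to T$ has cofiber $\Sigma I\otimes_RS$, which is $(m+1)$-connective. Hence $T$ is connective and the map is surjective on $\pi_i$ for $i\leq m$. It is injective on all homotopy groups, because multiplication is a retraction of spectra.

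It follows that $\tau_{\leq m}S\simeq\tau_{\leq m}T$, so $\Phi(S)\to\Phi(T)$ is an equivalence. Its base change $\Phi(R)\to\Phi(S)$ is then an equivalence too. This proves the claim.

Suppose that $m\geq1$. For every connective algebra $R$, the map $\tau_{\leq m}R\to\tau_{\leq m-1}R$ is a square-zero extension with $m$-connective fiber \cite[Corollary 7.4.1.28]{HA}. By the claim, $\Phi$ is $(m-1)$-truncating. By induction it is truncating.

It remains to treat nilpotent extensions, and we may now assume that both algebras are discrete. Filtering by the powers of the kernel, we may also assume that the kernel has square zero. The map is then a square-zero extension in the above sense \cite[Corollary 7.4.1.27]{HA}, and the claim applies with $m=0$.
\end{proof}

\section{Connective windows of an algebra}\label{sec: windows}

In this section, $A$ is an arbitrary algebra. We approximate $\Perf(A)$ by quotients of categories of modules over connective algebras.

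\begin{construction}[Windows]\label{con: windows}
Let $0\leq w\leq\infty$. Let $\Ii_w$ be the full subcategory of $\Perf(\Lambda)$ on the objects $\Sigma^i\Lambda$, for the integers $0\leq i\leq w$. We view it as a category enriched in $\Lambda$-modules. Then $\Ii_w\otimes A$ is the full subcategory of $\Perf(A)$ on the objects $\Sigma^iA$. Taking connective covers of all the mapping modules, we set
\[ \Bb_w(A):=\tau_{\geq0}(\Ii_w\otimes A),\qquad \Pp_w(A):=\Perf\big(\Bb_w(A)\big). \]
The category $\Pp_w(A)$ is generated by the representable modules $P_i$, and
\[ \hom(P_l,P_i)\simeq\tau_{\geq0}\Sigma^{i-l}A. \]
When $w$ is finite, $\Pp_w(A)$ is the category of perfect modules over the connective algebra $\End(P_0\oplus\dots\oplus P_w)$.

The inclusion of the connective covers induces a functor $L:\Pp_w(A)\to\Perf(A)$ with $LP_i\simeq\Sigma^iA$. For $i<w$, the unit of $A$ is an element of $\pi_0A\cong\pi_1\hom(P_i,P_{i+1})$. We denote the corresponding map and its cofiber by
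\[ \Sigma P_i\xrightarrow{\ \sigma_i\ }P_{i+1}\longrightarrow S_i. \]
Let $\Nn_w(A)$ be the thick subcategory of $\Pp_w(A)$ generated by the $S_i$. The \emph{window of width $w$} is the quotient
\[ \Qq_w(A):=\Pp_w(A)/\Nn_w(A). \]
Since $L\sigma_i$ is an equivalence, $L$ descends to a functor $L:\Qq_w(A)\to\Perf(A)$. The whole construction is functorial in $A$ and in $w$.
\end{construction}

The category $\Nn_w(A)$ is not connective. What makes it tractable is that its generators are discrete modules.

\begin{lemma}\label{lem: discrete}
The $\Lambda$-module $\hom(P_l,S_i)$ is concentrated in degree $0$, where it is $\pi_{l-i-1}A$. This identification is natural in $A$.
\end{lemma}

\begin{proof}
Put $X=\Sigma^{i+1-l}A$. We have $\hom(P_l,\Sigma P_i)\simeq\tau_{\geq1}X$ and $\hom(P_l,P_{i+1})\simeq\tau_{\geq0}X$. Composition with $\sigma_i$ is a map between them over $X$, so it is the canonical map. Its cofiber is $\pi_0X$.
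\end{proof}

\begin{prop}\label{prop: window sees little}
Let $w$ be finite, and let $g:A\to A'$ be a map of algebras which is an isomorphism on $\pi_n$ for $-w\leq n\leq w$. Then the functor $\Nn_w(A)\to\Nn_w(A')$ is an equivalence. Moreover, every truncating invariant sends $\Qq_w(A)\to\Qq_w(A')$ to an equivalence.
\end{prop}

\begin{proof}
Let $g_!$ be extension of scalars from $\Bb_w(A)$-modules to $\Bb_w(A')$-modules, and let $g^*$ be its right adjoint. We mark with a prime the objects attached to $A'$. The functor $g_!$ sends $P_i$ to $P_i'$ and $\sigma_i$ to $\sigma_i'$, so it sends $S_i$ to $S_i'$.

We evaluate the unit $S_i\to g^*g_!S_i\simeq g^*S_i'$ on $P_l$. By Lemma \ref{lem: discrete}, we get the map $\pi_{l-i-1}(g)$. It is an isomorphism, because $-w\leq l-i-1\leq w-1$. The unit is therefore an equivalence, and
\[ \hom(S_j,S_i)\longrightarrow\hom(S_j',S_i')\simeq\hom(S_j,g^*g_!S_i) \]
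is an equivalence for all $i$ and $j$. Hence $g_!$ is fully faithful on $\Nn_w(A)$. Since it preserves the generators, it is an equivalence onto $\Nn_w(A')$.

Next, we have
\[ \pi_0\End(P_0\oplus\dots\oplus P_w)\cong\bigoplus_{0\leq i,l\leq w}\pi_{l-i}A. \]
So $g$ induces a map of connective algebras which is an isomorphism on $\pi_0$. A truncating invariant $\Phi$ therefore sends $\Pp_w(A)\to\Pp_w(A')$ to an equivalence. We conclude by comparing the fiber sequences $\Phi(\Nn_w)\to\Phi(\Pp_w)\to\Phi(\Qq_w)$ for $A$ and for $A'$.
\end{proof}

\begin{prop}\label{prop: colimit}
The functor $L$ induces an equivalence
\[ \colim_{w<\infty}\Qq_w(A)\simeq\Perf(A). \]
\end{prop}

\begin{proof}
We omit $A$ from the notation. The category $\Pp_\infty$ is the increasing union of the $\Pp_w$, and $\Nn_\infty$ is the increasing union of the $\Nn_w$. Quotients commute with colimits, so the left-hand side is $\Qq_\infty$.

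In $\Ind\Pp_\infty$, let $Y$ be the colimit of the sequence
\[ P_0\longrightarrow\Sigma^{-1}P_1\longrightarrow\Sigma^{-2}P_2\longrightarrow\cdots \]
formed by the desuspensions of the $\sigma_j$. We extend $L$ to ind-objects. It sends this sequence to a constant one, so $LY\simeq A$. The map
\[ \hom(P_l,\Sigma^{-j}P_j)\longrightarrow\hom_A(\Sigma^lA,A) \]
induced by $L$ is the $(-j)$-connective cover. Letting $j$ go to infinity, we see that
\begin{equation}\label{eq: Y}
\hom(X,Y)\longrightarrow\hom_A(LX,LY)
\end{equation}
is an equivalence for $X=P_l$. Hence it is an equivalence for all $X$ in $\Pp_\infty$.

As $L$ kills $\Nn_\infty$, the object $Y$ is right orthogonal to $\Nn_\infty$. The cofiber of $P_0\to Y$ is a colimit of extensions of shifts of the $S_j$, so it lies in $\Ind\Nn_\infty$. Thus $Y$ is the localization of $P_0$, and $\hom_{\Qq_\infty}(P_0,P_0)\simeq\hom(P_0,Y)$. By \eqref{eq: Y}, the functor $L$ identifies this module with $\hom_A(A,A)$.

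Finally, $P_0$ generates $\Qq_\infty$, in which $P_j\simeq\Sigma^jP_0$. Its image $A$ generates $\Perf(A)$. Therefore $L$ is an equivalence.
\end{proof}

\begin{cor}\label{cor: retract}
Let $A$ be of finite type. There is a finite $w$ such that the functor $R\mapsto\Perf(A\otimes R)$, defined on connective algebras, is a retract of the functor $R\mapsto\Qq_w(A\otimes R)$.
\end{cor}

\begin{proof}
By Proposition \ref{prop: colimit} and compactness, the identity of $\Perf(A)$ factors through a finite stage of the colimit. That is, there are a finite $w$ and a $\Lambda$-linear functor $s:\Perf(A)\to\Qq_w(A)$ such that $Ls\simeq\mathrm{id}$.

Let $R$ be a connective algebra. The mapping modules of $\Bb_w(A)\otimes R$ are connective. So the functor $\Bb_w(A)\otimes R\to\Ii_w\otimes A\otimes R$ factors through $\Bb_w(A\otimes R)$, naturally in $R$. The resulting functor
\[ \Pp_w(A)\otimes\Perf(R)\longrightarrow\Pp_w(A\otimes R) \]
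sends $\sigma_i\otimes R$ to $\sigma_i$, and hence descends to the quotients. We obtain functors
\[ \Perf(A)\otimes\Perf(R)\xrightarrow{s\otimes\mathrm{id}}\Qq_w(A)\otimes\Perf(R)\longrightarrow\Qq_w(A\otimes R)\xrightarrow{L}\Perf(A\otimes R) \]
which are natural in $R$. The last two compose to $L\otimes\mathrm{id}$. The full composite is therefore the canonical equivalence.
\end{proof}

\section{Truncating invariants in the finite type setting}\label{sec: main}

We now combine the two previous sections. We then draw a consequence for traces, which also lets us test the hypotheses.

\begin{thm}\label{thm: main}
Let $A$ be an algebra which is bounded below and of finite type, for example a smooth and proper algebra. Let $\Phi$ be a truncating invariant. Then the localizing invariant
\[ \Phi_A:=\Phi\big(\Perf(A)\otimes-\big) \]
is truncating. It sends every nilpotent extension to an equivalence.
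\end{thm}

\begin{proof}
The functor $\Phi_A$ is a localizing invariant, because tensor products preserve exact sequences. Choose $b\geq0$ such that $A$ is $(-b)$-connective, choose $w$ as in Corollary \ref{cor: retract}, and put $m=w+b$.

Let $R$ be a connective algebra. The fiber of
\[ g:A\otimes R\longrightarrow A\otimes\tau_{\leq m}R \]
is $A\otimes\tau_{\geq m+1}R$. It is $(w+1)$-connective, since $\Lambda$ is connective. So $g$ is an isomorphism on $\pi_n$ for all $n\leq w$. By Proposition \ref{prop: window sees little}, the map $\Phi(\Qq_w(g))$ is an equivalence. By Corollary \ref{cor: retract}, the map $\Phi_A(R)\to\Phi_A(\tau_{\leq m}R)$ is a retract of it, and is an equivalence as well.

We have shown that $\Phi_A$ is $m$-truncating. Proposition \ref{prop: descent on m} finishes the proof.
\end{proof}

\begin{thm}\label{thm: DGM}
Let $A$ be an algebra which is bounded below and of finite type, for example a smooth and proper algebra. For every nilpotent extension $R\to S$, the square
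\[
\begin{tikzcd}
K(A\otimes R) \rar\dar & \TC(A\otimes R)\dar\\
K(A\otimes S) \rar & \TC(A\otimes S)
\end{tikzcd}
\]
is cartesian. When $\Lambda$ is a $\qQ$-algebra, we may replace $\TC$ by $\HC^-(-/\qQ)$, and the map $\HP(A\otimes R/\qQ)\to\HP(A\otimes S/\qQ)$ is an equivalence.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm: main} to the invariants of Fact \ref{fact: truncating}.
\end{proof}

\begin{remark}
Truncating invariants satisfy excision and cdh descent \cite{LT}. By Theorem \ref{thm: main}, these properties hold for $K^{\inf}$ with coefficients in any smooth and proper category.
\end{remark}

Let $A$ be a dg $\qQ$-algebra and let $E$ be a perfect $A$-module. A morphism $f:E\to\Sigma^jE$ is a Hochschild cycle of length zero of $\Perf(A)$. Its class $\tr(f)\in\HH_{-j}(A/\qQ)$ is the \emph{trace} of $f$. For $j=2$, this is the categorical form of the semiregularity map of \cite{BF}.

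\begin{lemma}\label{lem: traces}
Let $A$ be a dg $\qQ$-algebra and let $j\geq1$. Let $D=\qQ\oplus\qQ\eta$, where $\eta$ has degree $j-1$ and $\eta^2=0$. Suppose that the square comparing $K$ with $\HC^-(-/\qQ)$ for the map $A\otimes_\qQ D\to A$ is cartesian. Then every class in $\HH_{-j}(A/\qQ)$ is the trace of a morphism $E\to\Sigma^jE$ of perfect modules.
\end{lemma}

\begin{proof}
We work over $\qQ$ and write $\mathsf B$ for Connes' operator. We have $\HH_*(A\otimes D)\cong\HH_*(A)\otimes\HH_*(D)$. We grade this group by the number of factors $\eta$, which we call the weight. The weight one part of $\HH_*(D)$ has basis $\eta$, $\mathsf B\eta$.

Let $\alpha\in\HH_{-j}(A)$. The operator $\mathsf B$ factors through negative cyclic homology. So the class
\[ \mathsf B(\alpha\otimes\eta)=\mathsf B\alpha\otimes\eta\pm\alpha\otimes\mathsf B\eta \]
lifts to the relative group $\HC^-_0$ of the map $A\otimes D\to A$. By hypothesis, it is the Dennis trace of an element of $K_0(A\otimes D)$. Every element of this group is the class of a perfect module $\tilde E$.

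A semifree model of $\tilde E$ has the form $(E\otimes D,\,d+\eta f)$. Here $E=\tilde E/\eta\tilde E$ is a perfect $A$-module and $f$ is a closed endomorphism of $E$ of degree $-j$. By the usual formula for the Dennis trace of a twisted object, the class of $\tilde E$ is sent to
\[ 1_E\pm1_E[\eta f]+(\text{terms of weight at least }2). \]
Its weight one part is $\pm\mathsf B(\tr(f)\otimes\eta)$. Comparing the coefficients of $\mathsf B\eta$ gives $\alpha=\tr(\pm f)$.
\end{proof}

\begin{cor}\label{cor: traces}
Let $A$ be a smooth and proper dg algebra over a field $k$ of characteristic zero, and let $j\geq1$. Every class in $\HH_{-j}(A/\qQ)$ is the trace of a morphism $E\to\Sigma^jE$ of perfect modules. If $k$ is algebraic over $\qQ$, the same holds for $\HH_{-j}(A/k)$.
\end{cor}

\begin{proof}
Theorem \ref{thm: DGM}, applied with $\Lambda=k$ to the extension $k\otimes_\qQ D\to k$, verifies the hypothesis of Lemma \ref{lem: traces}. If $k$ is algebraic over $\qQ$, then $\HH(k/\qQ)\simeq k$, so the two Hochschild homologies of $A$ agree.
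\end{proof}

\begin{examples}\label{ex: sharp}
Let $u$ have degree $-2$. For each of the following $\qQ$-algebras, the nonzero class $\mathsf Bu\in\HH_{-1}(A/\qQ)$ is not a trace. By Lemma \ref{lem: traces}, the conclusion of Theorem \ref{thm: DGM} fails for the extension $\qQ[\epsilon]/\epsilon^2\to\qQ$.
\begin{enumerate}
\item The algebra $A=\qQ[u^{\pm1}]$ is of finite type but is not bounded below. Every perfect module is a sum of shifts of $A$, so all traces have even degree. In particular, Theorem \ref{thm: DGM} does not extend to smooth and proper $\zZ/2$-graded algebras.
\item The algebra $A=\qQ[u]/u^2$ is proper. Every perfect module has a minimal model $(V\otimes A,\,ux)$, where $V$ is finite-dimensional and $x\in\End(V)$ has degree $1$. Let $f_0+uf_1$ be a closed endomorphism of degree $-1$. The coefficient of $\mathsf Bu$ in its trace is $\pm\str(f_0x)$. Now $f_0$ anticommutes with the nilpotent operator $x$. So $f_0x$ is nilpotent, and the coefficient is zero. Thus the finite type hypothesis cannot be dropped.
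\end{enumerate}
\end{examples}

\section{The curved case}\label{sec: curved}

In this section, we apply Theorem \ref{thm: DGM} to the existence of bounding cochains. Let $k$ be an algebraic extension of $\qQ$, so that $\HH(-/\qQ)\simeq\HH(-/k)$ on $k$-linear categories. We put $R_n=k[t]/t^n$.

\begin{defi}
A \emph{formal curved algebra} is a $\zZ$-graded $k[[t]]$-algebra $A$, degreewise $t$-adically complete and torsion free, with a $k[[t]]$-linear derivation $d$ of degree $-1$ and an element $\theta\in tA$ of degree $-2$ such that
\[ d^2=[\theta,-]\qquad\text{and}\qquad d\theta=0. \]
\end{defi}

With its $t$-adic filtration, $A$ is a curved associative algebra in the framework of \cite{BD}. Its reduction $A/t$ is a dg algebra. From now on, we assume that $A/t$ is smooth and proper over $k$. The case $\theta=0$ includes all smooth and proper dg algebras over $k[[t]]$.

\begin{defi}
A \emph{bounding cochain of order $n$} is a pair $(V,\delta)$, where $V$ is a finite-dimensional graded $k$-vector space and $\delta\in\End(V)\otimes_kA/t^n$ has degree $-1$. We require that
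\[ \theta+d\delta+\delta^2=0, \]
and that $\delta$ be strictly upper triangular modulo $t$ in some homogeneous basis of $V$.

These pairs are the objects of an $R_n$-linear dg category $\Tt_n$. The morphism complexes are $\Hom(V,V')\otimes_kA/t^n$, with differential $f\mapsto df+\delta'f-(-1)^{|f|}f\delta$. We set $\Cc_n:=\Perf(\Tt_n)$, and we call its objects the \emph{unobstructed modules of order $n$}.
\end{defi}

The objects of $\Tt_1$ are the twisted complexes over $A/t$, so $\Cc_1\simeq\Perf(A/t)$. The generator in the next proposition is the one of \cite{LV}.

\begin{prop}\label{prop: generator}
There is a torsion free dg $k[[t]]$-algebra $\Gamma$ with equivalences $\Cc_n\simeq\Perf(\Gamma/t^n)$ compatible with reduction. Each $\Gamma/t^n$ is smooth and proper over $R_n$.
\end{prop}

\begin{proof}
Write $\theta=t\theta'$. Since $A$ is torsion free, $d\theta'=0$. On $V=k\oplus\Sigma k$, choose operators $x$ of degree $1$ and $y$ of degree $-1$ with $x^2=y^2=0$ and $xy+yx=1$. The element $\delta=x\theta'-yt$ satisfies $d\delta=0$ and $\delta^2=-\theta$. Hence $G=(V,\delta)$ is a bounding cochain of every order. We put
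\[ \Gamma=\big(\End(V)\otimes_kA,\ d+[\delta,-]\big). \]

Modulo $t$, the object $G$ is a shift of the cone of $\theta'$. The class of $\theta'$ is nilpotent in the homology of the proper algebra $A/t$. For large $N$, the cone of $(\theta')^N$ therefore has $A/t$ as a summand, and it is an iterated extension of shifts of the cone of $\theta'$. So $G$ generates $\Cc_1$.

The morphism complexes of $\Tt_n$ are degreewise free over $R_n$, and their reductions modulo $t$ have finite-dimensional homology. By the homological perturbation lemma, they are homotopy equivalent to bounded complexes of finite free $R_n$-modules. In particular, $\Gamma/t^n$ is proper, and reduction modulo $t$ computes the derived tensor product $\Tt_n\otimes_{R_n}k$. The latter is thus a full subcategory of $\Cc_1$ containing $G$.

Let $X$ be a dg $\Tt_n$-module such that $X(G)$ is acyclic. Then $X\otimes_{R_n}k$ vanishes on $G$, and so it vanishes. As $R_n$ is a finite extension of copies of $k$, the module $X$ is acyclic. This shows that $G$ generates $\Cc_n$, that is, $\Cc_n\simeq\Perf(\Gamma/t^n)$.

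It remains to prove smoothness. Let $M$ be a module over an $R_n$-algebra $U$, and suppose that $M\otimes_{R_n}k$ is perfect over $U\otimes_{R_n}k$. By adjunction, $\hom_U(M,-\otimes_{R_n}k)$ commutes with direct sums. Filtering $R_n$ by the powers of $t$, we see that $\hom_U(M,-)$ does too, so $M$ is perfect. We apply this to the diagonal bimodule of $\Gamma/t^n$. Its reduction is perfect, because $\Gamma/t$ is Morita equivalent to $A/t$.
\end{proof}

We use Kaledin's theorem \cite{Kal} in the relative form proved by Mathew \cite[Theorem 1.3]{Mat}.

\begin{fact}\label{fact: Kaledin}
Let $\Cc$ be a smooth and proper dg category over a commutative $\qQ$-algebra $R$. The $R$-modules $\HH_i(\Cc/R)$ are finitely generated and projective, and the Hodge-to-de Rham spectral sequence degenerates. In particular, the maps $\HC^-_i(\Cc/R)\to\HP_i(\Cc/R)$ are injective.
\end{fact}

\begin{defi}\label{def: flat}
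The \emph{de Rham cohomology} of $A$ and its \emph{Hodge subspace} are
\[ \Hh:=\lim_n\HP_0(\Cc_n/R_n)\quad\supset\quad F^0\Hh:=\lim_n\HC^-_0(\Cc_n/R_n). \]
By Proposition \ref{prop: generator} and Theorem \ref{thm: DGM} with $\Lambda=R_n$, the maps $\HP(\Cc_n/k)\to\HP(\Cc_1/k)$ are equivalences. The \emph{horizontal continuation} of a class $\xi\in\HP_0(\Cc_1/k)$ is the element $\xi^\nabla\in\Hh$ formed by its images under the maps
\[ \HP_0(\Cc_1/k)\cong\HP_0(\Cc_n/k)\longrightarrow\HP_0(\Cc_n/R_n). \]
\end{defi}

The element $\xi^\nabla$ is the flat section through $\xi$ for the Gauss--Manin connection of Getzler \cite{Get}. We only use the description just given.

\begin{thm}\label{thm: Hodge}
Let $A$ be a formal curved algebra over an algebraic extension $k$ of $\qQ$, such that $A/t$ is smooth and proper. For a perfect $A/t$-module $E$, the following are equivalent.
\begin{enumerate}
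\item The horizontal continuation $\ch(E)^\nabla$ lies in $F^0\Hh$.
\item The class $[E]\in K_0(\Cc_1)$ lifts to $\lim_nK_0(\Cc_n)$.
\item For every $n$, the module $E$ belongs to the smallest triangulated subcategory of $\Cc_1$ containing the reductions of the unobstructed modules of order $n$.
\end{enumerate}
\end{thm}

In the third condition we allow shifts and cones, but no direct summands.

\begin{proof}
We start with (1) $\Rightarrow$ (2). By Proposition \ref{prop: generator}, Theorem \ref{thm: DGM} applies to $\Gamma/t^n$ over $\Lambda=R_n$ and to the extension $R_n\to k$. Passing to the limit over $n$, we get a cartesian square
\[
\begin{tikzcd}
\lim_nK(\Cc_n)\rar\dar&\lim_n\HC^-(\Cc_n/k)\dar\\
K(\Cc_1)\rar{\ch}&\HC^-(\Cc_1/k).
\end{tikzcd}
\]
By (1) and Proposition \ref{prop: appendix}, the class $\ch(E)\in\HC_0^-(\Cc_1/k)$ lifts to $\pi_0$ of the upper right corner. Hence $[E]$ lifts to $\pi_0\lim_nK(\Cc_n)$, and so to $\lim_nK_0(\Cc_n)$.

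We next prove (2) $\Rightarrow$ (3). The subcategory in (3) contains the generator $G$, so it is dense. By Thomason's theorem \cite[Theorem 2.1]{Tho}, an object belongs to a dense triangulated subcategory if and only if its class lies in the subgroup of $K_0$ generated by that subcategory. Here the subgroup is the image of $K_0(\Cc_n)\to K_0(\Cc_1)$, which contains $[E]$ by (2).

Finally, we prove (3) $\Rightarrow$ (1). For each $n$, condition (3) provides a lift $e_n\in K_0(\Cc_n)$ of $[E]$. The class $\ch(e_n)$ is the unique lift of $\ch(E)$ to $\HP_0(\Cc_n/k)$, and it comes from $\HC_0^-(\Cc_n/k)$. So the $n$th component of $\ch(E)^\nabla$ lies in $\HC_0^-(\Cc_n/R_n)$.
\end{proof}

\begin{remark}
The proof of Proposition \ref{prop: generator} works over any field $k$ of characteristic zero. In that generality, Theorem \ref{thm: DGM} still gives an exact criterion at each order: a class in $K_0(\Cc_1)$ lifts to $K_0(\Cc_n)$ if and only if its absolute Chern character lifts to $\HC_0^-(\Cc_n/\qQ)$. The assumption that $k$ be algebraic only serves to express this criterion through the Hodge filtration.
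\end{remark}

\appendix

\section{Hochschild homology over the formal disc}\label{app}

In this appendix, we compare absolute and relative cyclic homology for the categories $\Cc_n$ of Section \ref{sec: curved}. We consider the following complexes with circle action, in which the limits are homotopy limits:
\[ H^{\mathrm{abs}}:=\lim_n\HH(\Cc_n/k),\qquad H:=\lim_n\HH(\Cc_n/R_n). \]

\begin{lemma}\label{lem: sequence}
There is an equivariant fiber sequence
\[ H^{\mathrm{abs}}\longrightarrow H\xrightarrow{\ \kappa\ }\Sigma^2H \]
whose first map is the canonical one. Moreover, the two towers defining $H^{\mathrm{abs}}$ and $H$ are uniformly bounded below.
\end{lemma}

\begin{proof}
Put $P=k[t]$. The complex $\HH(P/k)$ has homology $P$ in degree $0$ and $P\,dt$ in degree $1$. Its Postnikov filtration is an equivariant fiber sequence of $\HH(P/k)$-modules
\[ \HH(P/k)\longrightarrow P\longrightarrow\Sigma^2P. \]
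Tensoring with $\HH(\Cc_n/k)$ over $\HH(P/k)$, we get equivariant fiber sequences
\begin{equation}\label{eq: sequence}
\HH(\Cc_n/k)\longrightarrow\HH(\Cc_n/P)\longrightarrow\Sigma^2\HH(\Cc_n/P),
\end{equation}
natural in $n$. We have to show that the map $\lim_n\HH(\Cc_n/P)\to H$ is an equivalence, and for this we may forget the circle action.

Put $M=\HH(\Gamma/P)$. Since $\Gamma/t^n\simeq\Gamma\otimes_PR_n$, we have
\[ \HH(\Cc_n/P)\simeq M\otimes_P\HH(R_n/P),\qquad\HH(\Cc_n/R_n)\simeq M\otimes_PR_n. \]
The fiber of the map between these two complexes is $M\otimes_P\tau_{\geq1}\HH(R_n/P)$.

The homology of $\HH(R_n/P)$ is $(t^{nj})/(t^{n(j+1)})$ in degree $2j\geq0$, and it vanishes in odd degrees. So the map
\[ \tau_{\geq1}\HH(R_{2n}/P)\longrightarrow\tau_{\geq1}\HH(R_n/P) \]
is zero on homology. Over the principal ideal domain $P$, a map between complexes with homology in even degrees is determined by its effect on homology. The map is therefore null. It follows that the tower of fibers has limit zero, as required.

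For the last assertion, $\HH(\Cc_n/R_n)$ is a finite extension of copies of the bounded complex $\HH(\Cc_1/k)$. The computation above shows that $\HH(\Cc_n/P)$ is a direct sum of nonnegative shifts of $\HH(\Cc_n/R_n)$. By \eqref{eq: sequence}, we get a lower bound for $\HH(\Cc_n/k)$ which does not depend on $n$.
\end{proof}

\begin{prop}\label{prop: appendix}
Let $\xi\in\HC_0^-(\Cc_1/k)$, and suppose that $\xi^\nabla$ lies in $F^0\Hh$. Then $\xi$ lifts to $\pi_0\lim_n\HC^-(\Cc_n/k)$.
\end{prop}

\begin{proof}
Homotopy fixed points commute with limits. Homotopy orbits for the circle commute with limits of uniformly bounded below towers, because $BS^1$ has finite skeleta. So the Tate construction commutes with our two limits as well. In view of Definition \ref{def: flat}, this gives
\[ (H^{\mathrm{abs}})^{hS^1}\simeq\lim_n\HC^-(\Cc_n/k),\qquad(H^{\mathrm{abs}})^{tS^1}\simeq\HP(\Cc_1/k). \]

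The groups $\HC_i^-(\Cc_n/R_n)$ and $\HP_i(\Cc_n/R_n)$ are finite-dimensional over $k$, so their towers have no $\lim^1$. Hence $\pi_0H^{hS^1}=F^0\Hh$ and $\pi_0H^{tS^1}=\Hh$. By Fact \ref{fact: Kaledin}, the map $\pi_iH^{hS^1}\to\pi_iH^{tS^1}$ is injective for all $i$.

By definition, $\xi^\nabla$ is the image of $\xi$ under $\pi_0(H^{\mathrm{abs}})^{tS^1}\to\pi_0H^{tS^1}$. So $\kappa(\xi^\nabla)=0$ in $\pi_{-2}H^{tS^1}$, by Lemma \ref{lem: sequence}. By hypothesis, $\xi^\nabla$ comes from a class $z\in\pi_0H^{hS^1}$, and injectivity gives $\kappa(z)=0$. Therefore $z$ lifts to a class $\tilde z\in\pi_0(H^{\mathrm{abs}})^{hS^1}$.

The image of $\tilde z$ in $\HC_0^-(\Cc_1/k)$ is the first component of $z$. This component and $\xi$ have the same image in $\HP_0(\Cc_1/k)$, so they are equal by Fact \ref{fact: Kaledin}. Thus $\tilde z$ is a lift of $\xi$.
\end{proof}

\begin{thebibliography}{FOOO09}

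\bibitem[BD20]{BD} J. Bellier-Mill\`es and G. C. Drummond-Cole, \emph{Homotopy theory of curved operads and curved algebras}, arXiv preprint (2020).

\bibitem[BEK14]{BEK} S. Bloch, H. Esnault and M. Kerz, \emph{Deformation of algebraic cycle classes in characteristic zero}, Algebr. Geom. 1 (2014).

\bibitem[BF03]{BF} R.-O. Buchweitz and H. Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003).

\bibitem[BGT13]{BGT} A. Blumberg, D. Gepner and G. Tabuada, \emph{A universal characterization of higher algebraic K-theory}, Geom. Topol. 17 (2013).

\bibitem[BKP18]{BKP} A. Blanc, L. Katzarkov and P. Pandit, \emph{Generators in formal deformations of categories}, Compos. Math. 154 (2018).

\bibitem[DGM13]{DGM} B. I. Dundas, T. Goodwillie and R. McCarthy, \emph{The local structure of algebraic K-theory}, Springer, 2013.

\bibitem[ES20]{ES} E. Elmanto and V. Sosnilo, \emph{On nilpotent extensions of $\infty$-categories and the cyclotomic trace}, arXiv:2010.09155.

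\bibitem[FOOO09]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem[Get93]{Get} E. Getzler, \emph{Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).

\bibitem[GG04]{GG} M. Green and P. Griffiths, \emph{Formal deformation of Chow groups}, in The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[Goo85]{Goo85} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology 24 (1985).

\bibitem[Goo86]{Goo86} T. Goodwillie, \emph{Relative algebraic K-theory and cyclic homology}, Ann. of Math. 124 (1986).

\bibitem[Kal17]{Kal} D. Kaledin, \emph{Spectral sequences for cyclic homology}, in Algebra, geometry, and physics in the 21st century, Birkh\"auser, 2017.

\bibitem[Kle22]{Kle} J. Klemenc, \emph{The stable hull of an exact $\infty$-category}, Homology Homotopy Appl. 24 (2022).

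\bibitem[Lev22]{Lev} I. Levy, \emph{The algebraic K-theory of the $K(1)$-local sphere}, arXiv preprint (2022).

\bibitem[LS25]{LS} I. Levy and V. Sosnilo, \emph{c-structures and trace methods beyond connective rings}, arXiv preprint (2025).

\bibitem[LT19]{LT} M. Land and G. Tamme, \emph{On the K-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem[Lur17]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[LV15]{LV} W. Lowen and M. Van den Bergh, \emph{The curvature problem for formal and infinitesimal deformations}, arXiv:1505.03698.

\bibitem[Mat20]{Mat} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020); arXiv:1710.09045.

\bibitem[Mor14]{Mor} M. Morrow, \emph{A case of the deformational Hodge conjecture via a pro Hochschild--Kostant--Rosenberg theorem}, C. R. Math. Acad. Sci. Paris 352 (2014).

\bibitem[NS18]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

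\bibitem[Pos18]{Pos} L. Positselski, \emph{Weakly curved $A_\infty$-algebras over a topological local ring}, M\'em. Soc. Math. Fr. 159 (2018).

\bibitem[Pri24]{Pri} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).

\bibitem[SW25]{SW} V. Saunier and C. Winges, \emph{On exact categories and their stable envelopes}, arXiv preprint (2025).

\bibitem[Tho97]{Tho} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

\bibitem[TV07]{TV} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\end{thebibliography}

\end{document}
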